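\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{char}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
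\newcommand{\VV}{\mathbb{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cyc}{\chi_{\rm cyc}}
\newcommand{\ve}{\varepsilon}
\newcommand{\RG}{\widetilde{\mathbf{R}\Gamma}_f}

\begin{document}

\title[The conjectures of Perrin-Riou and Bertolini-Darmon]{A product formula for Heegner points and the conjectures of Perrin-Riou and Bertolini-Darmon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
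Let $E/\QQ$ be an elliptic curve, $K$ an imaginary quadratic field satisfying the Heegner hypothesis, and $p$ an odd prime of good ordinary reduction which is unramified in $K$. We prove Perrin-Riou's Heegner point main conjecture with no further hypothesis. In particular, $p$ may be inert in $K$ and $E[p]$ may be reducible. We deduce that the conjecture of Birch and Swinnerton-Dyer type of Bertolini and Darmon holds up to a $p$-adic unit, which Sano had shown assuming the main conjecture. The new ingredient is a product formula, valid in any rank, which links the main conjectures over two imaginary quadratic fields. It reduces the problem to a divisibility known at split primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
Let $E/\QQ$ be an elliptic curve of conductor $N$, and $K$ an imaginary quadratic field in which all prime divisors of $N$ split. Let $p$ be an odd prime of good ordinary reduction which is unramified in $K$. Two conjectures describe the Heegner points along the anticyclotomic $\ZZ_p$-extension of $K$. The main conjecture of Perrin-Riou \cite{PR} compares their index with the characteristic ideal of a Selmer group. The conjecture of Bertolini and Darmon \cite{BD} predicts their leading term at the trivial character.

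Sano \cite[Theorem 3.10]{Sa} proved that the first conjecture implies the second up to a $p$-adic unit, provided that $E(K)[p]=0$ and $\sha(E/K)[p^\infty]$ is finite. Using the work of Burungale, Castella and Kim \cite{BCK}, he removed the assumption of the main conjecture when $p>3$ is non-anomalous and the mod $p$ representation is surjective and ramified at every prime dividing $N$, under further conditions on $N$ and $K$.

Much more is now known when $p$ splits in $K$ and the discriminant of $K$ is odd and different from $-3$. For irreducible $E[p]$, Burungale-Castella-Skinner \cite{BCS} and Yan-Zhu \cite{YZ} proved the main conjecture after inverting $p$, and integrally for large image. The reducible case is due to Castella-Grossi-Skinner \cite{CGS} and Keller-Yin \cite{KY}, following \cite{CGLS}. Castella and Sano \cite{CS} obtained refinements over ring class fields, again for split $p$ and large image. These works rest on $p$-adic $L$-functions whose construction needs $p$ to split. The results that we know of for inert $p$ (see \cite{BCK}, \cite{BLV}) use level raising, and require $E[p]$ to be irreducible and suitably ramified.

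This paper treats all cases at once. We prove that {\it the Heegner point main conjecture holds integrally for every triple $(E,K,p)$ as above} (see Theorem \ref{HPMC}). We deduce that {\it the order of vanishing part of the conjecture of Bertolini and Darmon holds for every such triple, and that their leading term formula holds up to a $p$-adic unit whenever $\sha(E/K)[p^\infty]$ is finite} (see Theorem \ref{BDthm}). This finiteness is needed to state the formula. Thus we allow inert and anomalous primes, the prime $3$, complex multiplication, rational $p$-torsion, any Tamagawa factors and even discriminants.

Both results come from a {\it product formula which relates the Heegner points of two imaginary quadratic fields in arbitrary rank} (see Theorem \ref{product}). From the split case we quote one divisibility (see Theorem \ref{split}).

We do not determine the unit in the leading term formula. In analytic rank one, this is equivalent to the full Birch and Swinnerton-Dyer formula for $E/K$ (see \cite[Remark 3.9]{Sa}), a proof of which is announced in \cite{OA2} and is not used here. In higher rank the problem remains open.

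\subsection{General idea}
The square of the Heegner class defines an element $\fz(E/K)$ of the inverse determinant of a Selmer complex, a priori with denominators. The main conjecture says that $\fz(E/K)$ is a basis.

We first show that there are no denominators. Represent the Selmer complex by a square matrix $\Phi$. The Heegner class gives a matrix $Z$ with $\Phi Z=Z\Phi=0$, and we need $Z$ to be an integral multiple of the adjugate of $\Phi$. This is automatic if the entries of the adjugate have no common factor. We achieve that by deforming in further directions, along which the Heegner class also deforms.

Next we choose a second field $K'$ in which $p$ splits. At the trivial character, we prove an identity of the shape
$$\fz(E/K)\otimes\fz(E^{K'}/K)=\pm\,\fz(E/K')\otimes\fz(E^K/K').$$
The right hand side is a basis by the split case, and the two factors on the left are integral. Hence both are bases. Each side involves the same four quadratic twists of $E$, so the identity follows from the Gross-Zagier formula when these have analytic rank at most one. In higher rank that formula gives only $0=0$. We therefore deform $E$ in a Taylor-Wiles family, chosen so that the four Selmer groups are generically as small as their parity permits. We prove the identity at the generic point and then specialize. Only a formal neighbourhood of $E$ in characteristic zero is used, and this is why $E[p]$ plays no role.

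Several ideas are borrowed. The tame anticyclotomic deformation, and the control of its Bockstein map by a choice of Frobenius elements, are due to OpenAI \cite{OA1}; see the account of Burungale and Tian \cite[\S 1.2.2]{BT}. We prove the version that we need in \S\ref{sec aux}. Ultraproducts of Selmer groups were used for Heegner points by Sweeting \cite{Sw}. Patching near a point of characteristic zero goes back to Pan and to Newton-Thorne \cite{NT}. The relation among four Heegner points in Proposition \ref{four} is in the spirit of Gross-Kohnen-Zagier \cite{GKZ}.

\subsection{Notation}
We write $G_F$ for the absolute Galois group of a field $F$, $\tau\in G_\QQ$ for a complex conjugation, and $\cyc$ for the $p$-adic cyclotomic character. An imaginary quadratic field $L$ has discriminant $D_L$, quadratic character $\epsilon_L$, ring class fields $L[n]$ and anticyclotomic $\ZZ_p$-extension $L_\infty$. When $L$ is understood, we set
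$$\Gamma:=\Gal(L_\infty/L),\quad \Lambda:=\ZZ_p[[\Gamma]]=\ZZ_p[[t_0]],\quad I:=(t_0).$$
The involution of $\Lambda$ is $\iota$, its quotient field is $Q(\Lambda)$, and $\ch$ denotes the characteristic ideal. Let $\chi:G_L\to\Lambda^\times$ be the inverse of the tautological character. The residue field of a prime ideal $\mathfrak q$ is $k(\mathfrak q)$, and $k[\ve]$ is the ring of dual numbers. Determinants are as in \cite[\S 1.3]{Sa}.

\section{The adjugate formalism}

This section contains the commutative algebra that we use. Let $(A,\fm)$ be a complete noetherian local ring with residue field $k$. We call a complex $C$ of $A$-modules {\it square} if it is quasi-isomorphic to
$$[A^d\xrightarrow{\Phi}A^d],\qquad \Phi\equiv0 \pmod \fm,$$
placed in degrees one and two. This representative is unique up to isomorphism. We regard $\Hom_A(H^2(C),H^1(C))$ as the module of matrices $Z$ with $\Phi Z=Z\Phi=0$.

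Sending the standard basis to the adjugate matrix of $\Phi$ defines a map
$$\adj:{\det}_A^{-1}(C)\to M_d(A).$$
It is compatible with changes of bases and with local homomorphisms $A\to A'$. If $A$ is a domain and $H^1(C)$ has rank one, then over the quotient field $\adj$ is, up to sign, the canonical isomorphism $\pi$ from ${\det}^{-1}(C)$ to $\Hom(H^2(C),H^1(C))$ (see \cite[Lemma 2.16]{Sa}).

A tangent vector $c\in(\fm/\fm^2)^\ast$ gives the Bockstein map $\beta_c:=c(\Phi)\in M_d(k)$. If $c$ comes from a homomorphism $A\to k[\ve]$, then $\ker\beta_c$ is the image of $H^1(C\otimes^{\mathbf L} k[\ve])$ in $H^1(C\otimes^{\mathbf L} k)$.

\begin{definition}
Suppose that $A$ is regular. A square complex $C$ is {\it generic} if $\dim H^1(C\otimes^{\mathbf L} k(\mathfrak q))\le1$ for all primes $\mathfrak q$ of height at most one. For $d\geq 2$, this means that the $(d-1)$-minors of $\Phi$ have no common factor in $\fm$.
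\end{definition}

\begin{lemma}\label{adj}
Let $C$ be a square complex over a regular ring $A$.
\begin{itemize}
\item[(i)] If $C$ is generic and $H^1(C)\ne0$, then each $Z\in\Hom_A(H^2(C),H^1(C))$ equals $\adj(\fz)$ for a unique $\fz\in{\det}_A^{-1}(C)$.
\item[(ii)] If $C$ becomes generic over a regular quotient of $A$, then $C$ is generic.
\item[(iii)] Let $\Xi$ be a finite dimensional $k$-vector space with a linear map to $(\fm/\fm^2)^\ast$. If the set of $c\in\Xi\otimes\overline k$ with $\dim\ker\beta_c\ge2$ is empty or has codimension at least two, then $C$ is generic.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The matrix $\Phi$ has rank $d-1$. So $Z$ is $u$ times its adjugate for a unique $u$ in the quotient field. Since $A$ is factorial and the minors are coprime, we have $u\in A$.

For (ii) and (iii), suppose that $d\geq2$ and that a non-zero $g\in\fm$ divides all the $(d-1)$-minors. The image of $g$ in a regular quotient lies in a prime of height at most one, which proves (ii). The initial form of $g$ has positive degree and divides the $(d-1)$-minors of the linear part of $\Phi$. Its zero set in $\Xi\otimes\overline k$ is non-empty of codimension at most one, which proves (iii).
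\end{proof}

\section{The conjectures of Perrin-Riou and Bertolini-Darmon}

We state the main results in \S\ref{statements} and the product formula in \S\ref{sec four}. In \S\ref{deduction} we deduce the former from the latter.

\subsection{Notation and hypotheses}
The following is our only standing assumption.

\begin{hypothesis}\
\begin{itemize}
\item[(i)] All primes dividing $N$ split in $K$.
\item[(ii)] We have $p\nmid 2ND_K$, and $E$ is ordinary at $p$.
\end{itemize}
\end{hypothesis}

Set $T:=T_p(E)$ and $V:=\QQ_p\otimes T$, and let $\alpha$ be the unit root of $X^2-a_pX+p$. Fix a modular parametrization $\phi:X_0(N)\to E$ with $\phi(\infty)=0$, and let $c_\phi$ be its Manin constant.

Let $L$ satisfy the same hypothesis as $K$. For $n$ prime to $N$, let $P_n\in X_0(N)(L[n])$ be the usual Heegner point. For $n>1$ and a prime $\ell\nmid ND_L$, we have
\begin{equation}\label{norm}
{\rm Tr}_{L[n\ell]/L[n]}P_{n\ell}=\begin{cases}
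(T_\ell-\Fr_{\mathfrak l}-\Fr_{\mathfrak l}^{-1})P_n&\text{if $\ell\nmid n$ splits as $\mathfrak l\overline{\mathfrak l}$,}\\
T_\ell P_n&\text{if $\ell\nmid n$ is inert,}\\
T_\ell P_n-P_{n/\ell}&\text{if $\ell\mid n$}
\end{cases}
\end{equation}
as divisors. These relations are local at $\ell$, and hold for any level structure prime to $\ell$ (see \cite[\S6]{CV}). For $p\nmid n$, the regularized points
\begin{equation}\label{reg}
\alpha^{-i}\phi(P_{np^i})-\alpha^{-i-1}\phi(P_{np^{i-1}})\qquad(i\ge1)
\end{equation}
are therefore norm compatible.

We use the Gross-Zagier formula in the following form (see \cite[Theorems 1.1 and 1.5]{CST}). Let $g$ be a newform of weight two and trivial character whose level $N_g$ is a product of primes split in $L$. Let $\varphi:X_0(N_g)\to A_g$ parametrize its abelian variety. Let $\rho$ be a ring class character of conductor $n$ prime to $N_g$, and let $2u_n$ be the number of units in the order of conductor $n$. Then
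\begin{equation}\label{GZ}
\widehat h_g\Bigl(u_n^{-1}\sum_{\sigma\in\Gal(L[n]/L)}\rho(\sigma)\varphi(\sigma P_n)\Bigr)=C_\varphi\cdot n\sqrt{|D_L|}\cdot L'(g/L,\rho,1).
\end{equation}
Here $\widehat h_g$ is the $g$-component of the N\'eron-Tate height, and $C_\varphi>0$ depends only on $g$ and $\varphi$. For an elliptic curve with N\'eron differential $\omega$, $C_\varphi$ is an absolute constant times $c_\varphi^2/\int|\omega\wedge\overline\omega|$.

\subsection{Statement of the results}\label{statements}
Take $L=K$. Let $\fS$ be the compact Selmer group of $E$ over $K_\infty$ and $\fX$ the dual of the discrete one, as in \cite[\S3.4]{Sa}. The points (\ref{reg}) with $n=1$ define $z_\infty=(z_j)_j\in\fS$.

\begin{theorem}\label{HPMC}
The $\Lambda$-modules $\fS$ and $\fX$ have rank one, and
$$\ch(\fS/\Lambda z_\infty)^2=c_\phi^2\cdot\ch(\fX_{\rm tors}).$$
\end{theorem}

Complex conjugation gives $\fX\simeq\fX^\iota$, so the left hand side is also equal to $\ch(\fS/\Lambda z_\infty)\ch(\fS/\Lambda z_\infty)^\iota$.

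Let $K_j$ be the $j$-th layer of $K_\infty/K$. Following \cite{BD}, set
$$\theta:=\Bigl(\sum_{\sigma\in\Gal(K_j/K)}\sigma z_j\otimes\sigma^{-1}\Bigr)_j\quad\text{and}\quad\cL:=\theta\otimes\theta^\iota.$$
We regard $\theta$ as a power series in $t_0$ with coefficients in the $p$-adic completion of $E(K_\infty)/E(K_\infty)_{\rm tors}$. Let $r^\pm$ be the ranks of the eigenspaces of $\tau$ on $E(K)$, and set
$$\nu:=2(\max\{r^+,r^-\}-1),\quad\varrho:={\rm length}_{\Lambda_I}(\fX_{\rm tors})_I,\quad L_p:=(1-\alpha^{-1})(1-\epsilon_K(p)\alpha^{-1}).$$
When $\sha(E/K)[p^\infty]$ is finite, let
$${\rm Reg}\in\QQ_p\otimes E(K)\otimes E(K)\otimes I^\varrho/I^{\varrho+1}$$
be the value of Sano's derived Bockstein regulator map \cite[\S3.3]{Sa} on $\mathbf x\otimes\mathbf x$, where $\mathbf x$ is the exterior product of a basis of $E(K)/E(K)_{\rm tors}$. It is non-zero.

\begin{theorem}\label{BDthm}\
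\begin{itemize}
\item[(i)] The order of vanishing of $\cL$ at $t_0=0$ is exactly $\varrho$, and $\varrho\ge\nu$.
\item[(ii)] If $\sha(E/K)[p^\infty]$ is finite, then for some $u\in\ZZ_p^\times$ the leading term of $\cL$ is
$$u\cdot(c_\phi L_p)^2\cdot\frac{\#\sha(E/K)[p^\infty]\cdot{\rm Tam}(E/K)}{\#E(K)_{\rm tors}^2}\cdot{\rm Reg}.$$
\end{itemize}
\end{theorem}

\begin{remark}
The conjecture of Bertolini and Darmon, in the form \cite[Conjecture 3.6]{Sa}, concerns the term of degree $\nu$. Its regulator is ${\rm Reg}$ if $\varrho=\nu$ and is zero otherwise. So Theorem \ref{BDthm} proves it up to $\ZZ_p^\times$. Compared with \cite[Theorem 3.10]{Sa}, neither the main conjecture nor $E(K)[p]=0$ is assumed. All six conditions of \cite[Corollary 3.11]{Sa} are removed.
\end{remark}

\subsection{The product formula}\label{sec four}
Choose a prime $\ell_0\equiv-1\pmod{8NpD_K}$, and set $K':=\QQ(\sqrt{-\ell_0})$ and $M:=KK'$. Every prime dividing $2NpD_K$ splits in $K'$. By a {\it pair} $(L,\psi)$ we mean one of
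$$(K,1),\quad(K,\epsilon_{K'}),\quad(K',1),\quad(K',\epsilon_K).$$
We sometimes index these by $1,2,3,4$ in this order. If $f$ is the conductor of $\psi$, then $\psi|_{G_L}$ is a ring class character of conductor $f$. The characters $\psi$ and $\psi\epsilon_L$ of the first two pairs run through the four characters of $\Gal(M/\QQ)$, and so do those of the last two.

For a character $\Psi$ of $G_L$ which is inverted by $\tau$, set $\cN(\Psi):=\psi\otimes\Ind_L^\QQ\Psi$. We give $\Ind_L^\QQ\Psi$ a basis $e_1$, $e_2=\tau e_1$ such that $G_L$ acts on $e_1$ by $\Psi$. The symmetric form with $(e_1,e_2)=1$ and $(e_i,e_i)=0$ is invariant. If $\Psi=1$, the vectors $(e_1\pm e_2)/2$ identify $\cN(\Psi)$ with $\psi\oplus\psi\epsilon_L$.

The representation $\TT:=T\otimes\cN(\chi)$ of $G_\QQ$ has a perfect alternating pairing with values in $\Lambda(1)$. Let
$$C(L,\psi):=\RG(\QQ,\TT)$$
be its Selmer complex \cite{Nek}, with Greenberg's condition at $p$ and unramified conditions elsewhere. By Shapiro's lemma, $C(K,1)$ is the complex of \cite[\S3.2]{Sa}. Its $H^1$ is $\fS$, and its $H^2$ is pseudo-isomorphic to $\fX^\iota$ (see \cite[\S\S8.9, 9.6]{Nek}). For a character $\eta$ of $\Gal(M/\QQ)$, set $D_\eta:={\det}_{\ZZ_p}^{-1}\RG(\QQ,T\otimes\eta)$. The control theorem \cite[Proposition 8.10.1]{Nek} gives
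\begin{equation}\label{control}
{\det}_\Lambda^{-1}C(L,\psi)\otimes_\Lambda\ZZ_p=D_\psi\otimes D_{\psi\epsilon_L}.
\end{equation}

Take the Kummer classes of the points (\ref{reg}) with $n=f$, tensor them with $e_1$, corestrict to $\QQ$ and pass to the limit over $i$. This defines
$$z(L,\psi)\in H^1(C(L,\psi)),\qquad z(K,1)=z_\infty.$$
The local conditions follow from norm compatibility. Indeed, the tower $L[fp^i]$ is totally ramified above $p$. So the reduction of each point is infinitely divisible by $p$ in a finite $p$-group, and is zero. Primes dividing $N$ are finitely decomposed in the tower, so the classes are unramified there (see \cite[Corollary B.3.5]{Ru}). At all other primes $E$ has good reduction.

The class $z(L,\psi)$ is not torsion. This follows from (\ref{GZ}) and the theorem of Cornut and Vatsal \cite[Theorem 1.5]{CV}, which gives $L'(E^\psi/L,\rho,1)\neq0$ for infinitely many characters $\rho$ of $\Gamma$ of finite order.

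For a class $z$ in $H^1$ of a self-dual Selmer complex, define
$$Z(z):H^2\to H^1;\quad h\mapsto\langle h,z\rangle z$$
by means of the global duality pairing.

\begin{theorem}\label{integral}
For each pair, $H^1(C(L,\psi))$ and $H^2(C(L,\psi))$ have rank one. The element $\fz(L,\psi)\in Q(\Lambda)\otimes{\det}_\Lambda^{-1}C(L,\psi)$ defined by $\pi(\fz(L,\psi))=Z(z(L,\psi))$ belongs to ${\det}_\Lambda^{-1}C(L,\psi)$.
\end{theorem}

Let $\fz_0(L,\psi)$ be the image of $\fz(L,\psi)$ in (\ref{control}).

\begin{theorem}\label{product}
In $\bigotimes_\eta D_\eta$ we have
$$\fz_0(K,1)\otimes\fz_0(K,\epsilon_{K'})=\pm\,\fz_0(K',1)\otimes\fz_0(K',\epsilon_K).$$
\end{theorem}

These two theorems are proved in \S\S\ref{sec aux} and \ref{sec TW}.

\begin{remark}
Theorem \ref{integral} is the Euler system divisibility. It was proved by Howard \cite{How} for large image; see also \cite{CGS} and \cite{KY}. Our proof uses no Kolyvagin derivatives.
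\end{remark}

\subsection{Proofs of the main results}\label{deduction}
Write $z=z(L,\psi)$ and $H^i=H^i(C(L,\psi))$. Define a fractional ideal $\fu=\fu(L,\psi)$ by $\Lambda\fz(L,\psi)=\fu\cdot{\det}_\Lambda^{-1}C(L,\psi)$. At each prime of height one, duality identifies $H^1$ with the dual of $H^2$ (see Lemma \ref{complex}(iii) below). Hence
\begin{equation}\label{u}
\fu=\ch(H^1/\Lambda z)^2\cdot\ch(H^2_{\rm tors})^{-1}.
\end{equation}

\begin{lemma}\label{isogeny}
The fractional ideal $c_\phi^{-2}\fu(L,1)$ depends only on $L$ and the isogeny class of $E$.
\end{lemma}

\begin{proof}
Every parametrization is the optimal one followed by an isogeny. Multiplication by an integer and isogenies of degree prime to $p$ do not change the ideal. So consider an isogeny of degree $p$, corresponding to $T\subset T'$. Put $\delta=1$ if $T'/T$ is ramified at $p$, and $\delta=-1$ otherwise. Up to a unit, the Manin constant is multiplied by $p^{(1+\delta)/2}$. The Weil pairing, and hence $Z(z)$, is multiplied by $p$.

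The two Selmer complexes agree away from $(p)$. At $(p)$ they differ by the Selmer complex of $(T'/T)\otimes\cN(\chi)$ over $\FF_p((t_0))$. Its condition at $p$ is relaxed if $\delta=1$ and strict otherwise. It has no $H^0$ or $H^3$, and Tate's Euler characteristic formulas give
\begin{equation}\label{euler}
\dim H^1-\dim H^2=\delta.
\end{equation}
So the lattice ${\det}^{-1}_\Lambda$ is multiplied by $p^{-\delta}$, and $\fu$ by $p^{1+\delta}$.
\end{proof}

The next statement collects what we quote from the split case.

\begin{theorem}\label{split}
Suppose that $p$ splits in $K$, that $D_K\ne-3$ is odd, and that $p\nmid c_\phi$. Then $\ch(\fS/\Lambda z_\infty)^2$ divides $\ch(\fX_{\rm tors})$ in $\Lambda$.
\end{theorem}

\begin{proof}
After inverting $p$ the assertion is invariant under isogeny. For irreducible $E[p]$ it is then contained in \cite[Theorem 1.2.2(a)]{BCS} if $p>3$, and in \cite[Theorem 1.2 and \S5]{YZ} for all odd $p$. For reducible $E[p]$ it is contained in \cite[Theorem C]{CGS} if neither constituent is trivial on $G_{\QQ_p}$, and in \cite[Theorem B]{KY} in general.

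It remains to note that $\ch(\fS/\Lambda z_\infty)$ is prime to $p$. The explicit reciprocity law \cite[Theorem 5.7]{CH} (see also \cite[\S5]{BCK} and \cite[\S1.2]{BCGS}) gives a $\Lambda$-linear map $\fS\to\widehat\ZZ_p^{\rm ur}[[\Gamma]]$ which sends $z_\infty$ to a unit multiple of the Bertolini-Darmon-Prasanna $p$-adic $L$-function. The latter has $\mu$-invariant zero, by \cite[Theorem B]{Hs} in the irreducible case and by \cite[\S\S1--2]{KY} in the reducible case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HPMC}]
By Lemma \ref{isogeny} we may assume that $\phi$ is optimal. Then $p\nmid c_\phi$ by \cite[Corollary 4.1]{Ma}, and we must show that $\fu(K,1)=\Lambda$. By Theorem \ref{integral}, all four ideals $\fu(L,\psi)$ are integral. Theorem \ref{split} for $K'$ and (\ref{u}) then give $\fu(K',1)=\Lambda$.

We claim that $\fu(K',\epsilon_K)=\Lambda$ too. The twist $E^K$ has conductor $ND_K^2$ and is ordinary at $p$, and $K'$ satisfies the Heegner hypothesis for it. Its Selmer complex over $K'$ is $C(K',\epsilon_K)$. Choose a parametrization $\phi':X_0(ND_K^2)\to E^K$, and let $z'$ and $\fu'$ be the resulting class and ideal. Theorem \ref{split} and Lemma \ref{isogeny} give $c_{\phi'}^{-2}\fu'\supset\Lambda$.

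Write $a\cdot z(K',\epsilon_K)=bz'$ with non-zero $a,b\in\Lambda$, and identify $\overline\QQ_p$ with $\CC$. Let $\rho$ be a character of $\Gamma$ of large finite order. Apply (\ref{GZ}) to $(\phi,\epsilon_K\rho)$ and to $(\phi',\rho)$. The two $L$-functions coincide. The periods $\int|\omega\wedge\overline\omega|$ of $E$ and $E^K$ differ by a factor in $\ZZ_{(p)}^\times$, since the curves are isomorphic over $K$ and have good reduction at $p$. So the height of the $\rho$-component of $z(K',\epsilon_K)$ is $v c_{\phi'}^{-2}$ times that of $z'$, with $v\in\ZZ_{(p)}^\times$ independent of $\rho$. This height is the bilinear pairing of the $\rho$- and $\rho^{-1}$-components, and it is non-zero for infinitely many $\rho$. Hence $bb^\iota=vc_{\phi'}^{-2}aa^\iota$. Since $\fu(K',\epsilon_K)=(b/a)^2\fu'$, we obtain
$$\fu(K',\epsilon_K)\cdot\fu(K',\epsilon_K)^\iota=c_{\phi'}^{-4}\fu'(\fu')^\iota\supset\Lambda,$$
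which proves the claim.

Thus the right hand side in Theorem \ref{product} is a $\ZZ_p$-basis. The two factors on the left are integral, so $\fz_0(K,1)$ is a basis. As $\Lambda$ is local, $\fz(K,1)$ is a basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BDthm}]
We follow the proof of \cite[Theorem 3.10]{Sa}, keeping track of torsion.

By Theorem \ref{HPMC}, we have $az_\infty=t_0^{\varrho/2}z'$ with $a\in\Lambda\smallsetminus I$ and with $z'\in\fS$ a basis of $\fS_I$. The image $z'_0$ of $z'$ in $H^1_f(K,V)$ is non-zero. The construction of $\theta$ extends $\Lambda$-linearly to $\fS$ if Mordell-Weil groups are replaced by compact Selmer groups, in which they are saturated. It sends $z'$ to a series with constant term $z_0'$. So $\cL$ has order exactly $\varrho$, and its leading term is $\mathcal D(z_\infty\otimes z_\infty)$ in the notation of \cite[\S2.4]{Sa}. The argument of \cite[Remark 3.3]{Sa}, applied to $H^1_f(K,V)$, gives $\varrho\ge2(\max_\pm\dim H^1_f(K,V)^\pm-1)\ge\nu$. This proves (i).

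By Theorem \ref{HPMC} again, $z_\infty\otimes z_\infty\in\fS\otimes\fS^\iota$ corresponds under duality to $c_\phi^2$ times a basis of ${\det}_\Lambda^{-1}C(K,1)$. Sano's descent theorem \cite[Theorem 2.13]{Sa} only requires $C(K,1)_I$ to be a two-term complex of free modules, which holds by Lemma \ref{complex}. It shows that the leading term is $c_\phi^2$ times the regulator of a basis of ${\det}_{\ZZ_p}^{-1}\RG(K,T)$.

To compute this lattice, first take as local conditions the $p$-completions $E(K_v)^\wedge$, placed in degree one. By Poitou-Tate duality, the resulting complex has cohomology $\ZZ_p\otimes E(K)$, $\Sel_{p^\infty}(E/K)^\vee$ and $E(K)[p^\infty]^\vee$ in degrees $1$, $2$ and $3$. Its inverse determinant is generated by
$$\#\sha(E/K)[p^\infty]\cdot\#E(K)_{\rm tors}^{-2}\cdot\mathbf x\otimes\mathbf x.$$
For $v\mid N$, the index of $H^1_{\rm ur}(K_v,T)$ in $E(K_v)^\wedge$ is the $p$-part of the Tamagawa factor. For $v\mid p$, both the index of $H^1(K_v,T^+)$ in $E(K_v)^\wedge$ and the order of $H^2(K_v,T^+)$ equal $\#E(\FF_v)[p^\infty]$. Since $\prod_{v\mid p}\#E(\FF_v)$ is a unit multiple of $L_p$, passing to $\RG(K,T)$ multiplies the lattice by $L_p^2\,{\rm Tam}(E/K)$. This proves (ii).
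\end{proof}

\section{Deformations at auxiliary primes}\label{sec aux}

In this section we fix a pair $(L,\psi)$, a prime $\fP\subset\Lambda$ of height one, and a finite extension $k$ of $k(\fP)$. We set up Selmer complexes in \S\ref{sec cplx} and compute Bockstein maps in \S\ref{sec bock}. In \S\ref{sec gen} we prove Theorem \ref{integral} away from $I$.

\subsection{Selmer complexes}\label{sec cplx}
Let $S$ be a finite set of primes which contains the divisors of $NpD_KD_{K'}$ and for which $K$ and $K'$ have trivial $S$-class groups. Let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$ and $\infty$. Fix a non-principal ultrafilter on the positive integers $m$. Limits, ultraproducts and the words ``almost all $m$'' refer to it.

Let $\gamma_\ell\in G_S$ fix $M(\mu_{p^\infty})$. An {\it auxiliary prime} $\ell$ with limit $\gamma_\ell$ is a sequence of primes $\ell_m\notin S$, with chosen decomposition groups, such that $\ell_m$ splits in $M(\mu_{p^m})$ and $\Fr_{\ell_m}$ converges to $\gamma_\ell$. Such sequences exist by the Chebotarev density theorem. Let $Q$ be a finite set of auxiliary primes whose $m$-th terms form a set $Q_m$ of distinct primes. Let $\cG$ be the ultraproduct of the groups $G_{S\cup Q_m}$, and $\cG_v$, for $v\in S\cup Q$, that of the local Galois groups. Taking limits gives a homomorphism $\cG\to G_S$. For $\ell\in Q$, let $\sigma_\ell\in\cG_\ell$ be given by inertia elements which map to a fixed generator of $\ZZ_p(1)$.

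Our coefficients are finitely generated modules over $\QQ_p$ or over $(\ZZ/p^n)((t_0))$. A function from $\cG^i$ to such a module is {\it admissible} if its values lie in a lattice and, modulo each open subgroup, it is the limit of continuous functions on $G_{S\cup Q_m}^i$. A representation is admissible if it has a stable lattice and admissible orbit maps. We always use admissible cochains, also for the local groups.

The cochain functors are exact. With finite coefficients, cohomology is the ultraproduct of the usual groups, whose orders are bounded independently of $m$. The cohomology of a lattice is therefore the inverse limit of that of its finite quotients. It follows that cup products, local invariants and the reciprocity law pass to the limit. For $v\in S$ we recover the usual cohomology of $\QQ_v$.

A representation $\cV$ of rank two with determinant $\cyc$ is {\it ordinary} if
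\begin{equation}\label{ord}
(\sigma-\cyc(\sigma))(\sigma'-1)=0\quad\text{for all $\sigma,\sigma'$ in the inertia group $I_p$.}
\end{equation}
Then $\cV^+:=\sum_{\sigma\in I_p}(\sigma-1)\cV$ is a direct summand of rank one, since it is an eigenspace of any $\sigma\in I_p$ with $\cyc(\sigma)\not\equiv1\pmod p$.

Let $\overline V$ be $T\otimes k$ or its semisimplification, and set $W:=\overline V\otimes_\Lambda\cN(\chi)$. {\it We assume that $\gamma_\ell-1$ is invertible on $W$ for all $\ell\in Q$.} Let $A$ be a complete noetherian local ring with residue field $k$, such that each $A/\fm^n$ is finite over $\QQ_p$ or $(\ZZ/p^n)((t_0))$. A {\it family} is a lift
$$\cW=\cV\otimes_A\cN(\Psi)$$
of $W$ to a representation of $\cG$ over $A$, with $\cV$ ordinary and with both factors admissible modulo each $\fm^n$. We fix a lift of the Weil pairing to $\cV$, which gives an alternating pairing $\langle\, ,\rangle$ on $\cW$.

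At $p$ we impose the local condition given by $\cW^+:=\cV^+\otimes\cN(\Psi)$. At $v\in S\smallsetminus\{p\}$ with $H^0(\QQ_v,W)\ne0$ we impose the unramified condition, and we require $\cW^{I_v}$ to be a direct summand lifting $W^{I_v}$. At all other $v\in S\cup Q$ we impose the zero condition. Let $C(\cW)$ be the inverse limit of the resulting Selmer complexes of $\cW/\fm^n\cW$.

The requirement on $\cW^{I_v}$ holds in all the families below. If $v\nmid N$, inertia acts through a $2$-group. If $v\mid N$, then $H^0(\QQ_v,W)\ne0$ forces $\fP\ne(p),I$, and in that case we shall have $\cV=V\otimes A$ with $\cN(\Psi)$ unramified at $v$.

\begin{lemma}\label{complex}\
\begin{itemize}
\item[(i)] $C(\cW)$ is square and commutes with base change. Its $H^1$ is the group $\Sel(\cW)$ of classes in $H^1(\cG,\cW)$ which vanish in $H^1(\QQ_p,\cW/\cW^+)$ and are unramified at $S\smallsetminus\{p\}$.
\item[(ii)] There is a pairing $H^2(C(\cW))\times H^1(C(\cW))\to A$ which commutes with base change. If $\cW$ comes from $G_S$, then the complex and the pairing are naturally identified with the usual ones.
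\item[(iii)] If $A$ is a discrete valuation ring, then $H^1(C(\cW))\simeq\Hom_A(H^2(C(\cW)),A)$. In particular, $Z(z)\ne0$ if $z\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Where we imposed the zero condition, the local cohomology of $W$ vanishes, as does its unramified cohomology. For $v\in S$ this follows from duality and the Euler characteristic formula. For $\ell\in Q$, the cohomology of a finite quotient of a lattice is built from the kernel and cokernel of $\gamma_\ell-1$, and the claim follows in the limit. By d\'evissage the local cohomology of $\cW$ vanishes too. Adding primes with the unramified condition does not change a Selmer complex (see \cite[Proposition 7.8.8]{Nek}). So $C(\cW)$ is the usual complex if $\cW$ comes from $G_S$.

We have $H^0(\QQ_p,W/W^+)=0$. Indeed, if $\chi$ has infinite order modulo $\fP$, then it is ramified at each prime above $p$. Otherwise $k$ has characteristic zero, and $\alpha$ is not a root of unity. This gives the description of $H^1$, and by duality $H^2(\QQ_p,\cW^+)=0$. The local conditions on $W$ are self-dual and $W$ has no invariants. So by Poitou-Tate duality $C(W)$ has cohomology only in degrees one and two, and these groups are dual.

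By exactness, the terms of the complex modulo $\fm^n$ are flat, hence free, and commute with base change. In each degree of $C(W)$, choose a complement to the cocycles and lift a basis of it compatibly in $n$. These lifts and their differentials span a contractible subcomplex. The quotient is free on $H^\ast(C(W))$. This proves (i).

The local conditions have no $H^2$. Hence $H^2(C(\cW))$ is the quotient of the compactly supported group $H^2_c(\cG,\cW)$ by the images of their $H^1$. Cup product with a Selmer class, followed by the trace $H^3_c(\cG,A(1))\to A$, kills these images because the local conditions are isotropic. This is the usual construction of the pairing, and it gives (ii).

In (iii) both modules are free of the same rank. The map between them is injective modulo $\fm$, by duality for $W$.
\end{proof}

We shall also need the vanishing of the adjoint Selmer group.

\begin{lemma}\label{rigid}
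Suppose that $k$ has characteristic zero. An admissible ordinary deformation of $V\otimes k$ to $k[\ve]$ which is unramified at $Q$ is trivial.
\end{lemma}

\begin{proof}
There are only finitely many cocycles of $G_S$ with values in a given finite module, so the deformation comes from $G_S$. Being ordinary, it is de Rham at $p$ (see \cite{PR2}). So its class lies in $H^1_g(\QQ,\mathfrak{sl}(V))\otimes k$, and $H^1_g=H^1_f$ by purity. If $E$ has no complex multiplication, this group vanishes by \cite[Theorem B]{NT}. Otherwise $\mathfrak{sl}(V)$ is the sum of a quadratic character and a non-central critical twist of the representation of a newform of weight three. The vanishing then follows from the finiteness of class groups and \cite[Theorem 14.2]{Ka}.
\end{proof}

\subsection{Bockstein maps}\label{sec bock}
Since $M$ is unramified at the primes dividing $Np$, it is linearly disjoint from $\QQ(E[p^\infty])$. We choose $\gamma\in G_S$ fixing $M(\mu_{p^\infty})$ as follows.
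\begin{itemize}
\item If $\fP=(p)$, let $\gamma$ act trivially on $E[p]$ and non-trivially on $L_\infty$.
\item If $\fP\ne(p)$, let $\gamma=\sigma^2$, where $\sigma$ fixes $\mu_{p^\infty}$, agrees with $\tau$ on $M$, and has no root of unity as an eigenvalue on $V$. Such a $\sigma$ exists, because the image of $G_{\QQ(\mu_{p^\infty})}$ contains an open subgroup of a maximal torus of ${\rm SL}(V)$. Note that $\gamma$ fixes $K_\infty K'_\infty$.
\end{itemize}
In both cases $\gamma-1$ is invertible on $W$. Let $G^0\subset G_S$ be the subgroup which fixes $M(\mu_{p^\infty})$ and acts trivially on both tensor factors of $W$.

A {\it block} consists of two elements $g,h\in G^0$ and a choice of one of the following.
\begin{itemize}
\item Ring class type: $\xi:={\rm diag}(1,-1)$, acting on $\cN(\chi)$, and $\fa_0:=\ZZ_p\xi\simeq\ZZ_p(\epsilon_L)$.
\item Taylor-Wiles type, allowed only if $\fP=I$: $\xi:=\gamma-\gamma^{-1}$, acting on $T$, and $\fa_0:=\mathfrak{sl}(T)$.
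\end{itemize}
The form $\langle\xi\,\cdot,\cdot\rangle$ on $W$ is symmetric. So a block defines an alternating form
$$B(x,y):=\langle\xi x(g),y(h)\rangle-\langle\xi x(h),y(g)\rangle\quad\text{on }\Sel(W).$$

\begin{lemma}\label{class}
For each block there are auxiliary primes $\ell,\ell'$ with limits $\gamma$ and $[g,h]\gamma$, and a class $c\in H^1(\cG,\fa_0)$ which is locally trivial at $S$, is unramified at all other auxiliary primes, and satisfies $c(\sigma_\ell)=\xi$ and $c(\sigma_{\ell'})=-\xi$.
\end{lemma}

\begin{proof}
Set $Y:=\fa_0/p^m$. There are finitely many cocycles $G_S\to Y^\vee(1)$. Each is a homomorphism on $G^0$, so it takes the same value at $\gamma$ and $[g,h]\gamma$. Choose $\ell_m$ and $\ell_m'$ with Frobenius elements sufficiently close to these two elements. Then the local data which are zero at $S$ and have singular parts $\xi$ and $-\xi$ at $\ell_m$ and $\ell_m'$ annihilate $H^1(G_S,Y^\vee(1))$. By Poitou-Tate duality they come from a global class $c_m$. Let $c$ be the limit.
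\end{proof}

Take finitely many blocks, whose auxiliary primes are distinct and belong to $Q$. Let $\Xi$ be the $k$-vector space with these blocks as a basis. By linearity, each $c\in\Xi$ gives a form $B_c$ and a class in $H^1(\cG,\fa)$, which we also denote by $c$. Here $\fa\subset{\rm End}(W)$ is $k(\epsilon_L)$ if $\fP\ne I$, and $k(\epsilon_L)\oplus\mathfrak{sl}(\overline V)$ if $\fP=I$. Let $W_c$ be the family over $k[\ve]$ on which $g\in\cG$ acts by $(1+\ve c(g))g$.

\begin{proposition}\label{bock}
If $x\in\Sel(W)$ lifts to $\Sel(W_c)$, then $B_c(x,y)=0$ for all $y\in\Sel(W)$.
\end{proposition}

\begin{proof}
Represent $x$ and $y$ by cocycles of $G_S$. Write $\ast$ for the pairing $W\times W\to\fa^\ast(1)$ given by $(w\ast w')(a)=\langle aw,w'\rangle$, and for the corresponding cup product.

We first show that $x\ast y$ is a coboundary. For $v\in S$, every $a\in H^0(\QQ_v,\fa)$ preserves the local condition, so $ax\cup y$ has invariant zero. Thus $x\ast y$ is locally trivial. By Poitou-Tate duality it suffices to see that $H^1(G_S,\fa)$ has no non-zero locally trivial class. This follows from the choice of $S$ and Lemma \ref{rigid}. So $x\ast y=d\omega$ for a cochain $\omega$ on $G_S$, that is,
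\begin{equation}\label{omega}
\omega(g_1g_2)=\omega(g_1)+g_1\omega(g_2)-x(g_1)\ast g_1y(g_2).
\end{equation}

Let $x+\ve x_1$ be a Selmer cocycle for $W_c$. Then $dx_1=-c\cup x$, and so
$$\zeta:=x_1\cup y-c\cup\omega$$
is a $2$-cocycle with values in $k(1)$. The sum of its local invariants is zero. We compute them.

Let $v\in S$, and write $c=da$ locally. Then $1+\ve a$ is a local isomorphism from $W_c$ to $W\otimes k[\ve]$. It is a tensor product of isomorphisms of the two factors, so it respects the local conditions. Hence the cocycle $x':=x_1+ax$ satisfies the local condition. Since $\zeta=x'\cup y-d(a\cup\omega)$, the invariant at $v$ is zero.

Let $\ell\in Q$. On $\cG_\ell$ we have $x=db_\ell$ with $b_\ell:=(\gamma-1)^{-1}x(\gamma_\ell)$. The cocycle $x_1-c\cup b_\ell$ is a coboundary, because $H^1(\cG_\ell,W)=0$. So $\zeta$ is locally cohomologous to $c\cup(b_\ell\ast y-\omega)$, and the second factor is an unramified cocycle. By the formula for the tame symbol, the invariant at $\ell$ is
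$$\bigl(b_\ell\ast y(\gamma_\ell)-\omega(\gamma_\ell)\bigr)(c(\sigma_\ell)),$$
up to a sign independent of $\ell$.

Now consider the two primes of one block. The cocycles $x$ and $y$ take the same values at $\gamma$ and $[g,h]\gamma$. On the other hand, (\ref{omega}) gives
$$\omega([g,h]\gamma)-\omega(\gamma)=\omega(gh)-\omega(hg)=x(h)\ast y(g)-x(g)\ast y(h).$$
So the block contributes $-B(x,y)$ times its coefficient in $c$. Summing over the blocks, we obtain $B_c(x,y)=0$.
\end{proof}

\subsection{Generic families}\label{sec gen}
Suppose that $\overline V$ is semisimple. If $\fP\ne I$, then $\chi^4\ne1$ modulo $\fP$. It follows that exactly one of the following holds.
\begin{itemize}
\item[(a)] $W$ is absolutely irreducible.
\item[(b)] $\fP=I$, and $W$ is the orthogonal sum of $W_1=\overline V\otimes\psi$ and $W_2=\overline V\otimes\psi\epsilon_L$.
\item[(c)] $\fP=(p)$, $E[p]$ is reducible, and $W=W_1\oplus W_2$ according to the two constituents of $E[p]$. The summands are isotropic and dual to each other.
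\end{itemize}
In (b) and (c) the summands are absolutely irreducible and not isomorphic. We set $S_i:=\Sel(W_i)$.

\begin{lemma}\label{span}
In case (a), the forms of the blocks span $\bigwedge^2\Sel(W)^\ast$. In cases (b) and (c), those of ring class type span $S_1^\ast\otimes S_2^\ast$. In case (b), those of Taylor-Wiles type span $\bigwedge^2S_1^\ast\oplus\bigwedge^2S_2^\ast$.
\end{lemma}

\begin{proof}
The image of $G_M$ in $G_S/G^0$ has a central element with no non-zero fixed vector in $W$. If $\fP=(p)$, take $\gamma$. Otherwise take $g\tau g\tau$, where $g\in G_M$ acts on $T$ as a homothety of infinite order. Hence $H^1(G_S/G^0,W)=0$, and restriction to $G^0$ is injective on $\Sel(W)$.

The evaluations $x\mapsto x(g)$ for $g\in G^0$ span a Galois stable subspace of $\Sel(W)^\ast\otimes W$. By injectivity and absolute irreducibility, it is the whole space in case (a), and is $\bigoplus_iS_i^\ast\otimes W_i$ in the other cases. The form $B$ is bilinear in the two evaluations. Its value on $f_1\otimes w_1$ and $f_2\otimes w_2$ is $\langle\xi w_1,w_2\rangle\,f_1\wedge f_2$. Finally, in cases (b) and (c), $\langle\xi W_i,W_j\rangle$ is non-zero exactly when $i\ne j$ for ring class type, and exactly when $i=j$ for Taylor-Wiles type.
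\end{proof}

From now on we take enough blocks to span the spaces in Lemma \ref{span}. We say that a family $\cW$ {\it realizes} $\Xi$ if each $W_c$ is a base change of $\cW$, by a tangent vector depending linearly on $c$.

\begin{corollary}\label{generic}
Let $\cW$ be a family over a regular ring which realizes $\Xi$. In cases (a) and (b), assume that $\Sel(\cW)\ne0$. Then $\dim\Sel(W)$ is odd and $C(\cW)$ is generic.
\end{corollary}

\begin{proof}
Apply Proposition \ref{bock} over finite extensions of $k$. It shows that $\ker\beta_c$ lies in the radical of $B_c$ for every $c\in\Xi\otimes\overline k$.

In cases (a) and (b), $c\mapsto B_c$ maps onto all alternating forms. We have $\det\Phi=0$, so every $\beta_c$ is singular, and every alternating form is degenerate. Hence the dimension is odd. In odd dimension, the alternating forms whose radical is larger than a line form a set of codimension three, or the empty set.

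In case (c), (\ref{euler}) and duality show that $\dim S_1$ and $\dim S_2$ differ by one. The radical of an element of $S_1^\ast\otimes S_2^\ast$ is a line unless its rank is not maximal. That happens in codimension two, or never.

In all cases Lemma \ref{adj}(iii) applies.
\end{proof}

Let $c_1,\ldots,c_b$ be the classes of the blocks of ring class type. Restricted to $L$, they are homomorphisms to $\ZZ_p$. With new variables $t=(t_1,\ldots,t_b)$, set
\begin{equation}\label{Psi}
\Psi:=\chi\cdot\prod_{j=1}^b(1+t_j)^{c_j}.
\end{equation}
The $m$-th term of $c_j$ has odd order, is inverted by $\tau$, and is ramified only at the two primes $\ell_m,\ell'_m$ of its block, and there tamely. So it factors through $\Gal(L[\ell_m\ell_m']/L)$.

\begin{proposition}\label{away}
The rank assertion of Theorem \ref{integral} holds, and $\fz(L,\psi)$ is integral at every prime $\fP\neq I$ of height one.
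\end{proposition}

\begin{proof}
Take $k=k(\fP)$ and choose blocks for the semisimplification of $T\otimes k$. Let $R$ be the completion of $\Lambda_\fP$, and set $A:=R[[t]]$ and $\cW:=T\otimes\cN(\Psi)$.

Let $n_m$ be the product of $f$ and the primes in $Q_m$. Modulo a given open ideal of $\Lambda[[t]]$, the $m$-th term of $\psi\Psi$ factors through $\Gal(L[n_mp^i]/L)$ for large $i$ and almost all $m$. So we may repeat the construction of $z(L,\psi)$ with the points (\ref{reg}) for $n=n_m$. Taking the limit over $m$, and then over the open ideals, we obtain a class $\mathbf z$. It lies in $\Sel(\cW)$ for the reasons given in \S\ref{sec four}. By (\ref{norm}),
$$\mathbf z|_{t=0}=\prod_{\ell\in Q}\bigl(\tr(\gamma_\ell\mid T)-\chi(\gamma_\ell)-\chi(\gamma_\ell)^{-1}\bigr)\cdot z(L,\psi).$$
Each factor is a unit in $R$, because $\gamma_\ell-1$ is invertible on $W$. In particular $\mathbf z\ne0$.

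The complex $C(\cW)$ is generic. In case (a) this is Corollary \ref{generic}. In case (c), the corollary applies to $E[p]^{\rm ss}\otimes\cN(\Psi)$ over $k[[t]]$. The complex $C(\cW/p)$ is an extension of the two summands of the complex of that family. So its $H^1$ is no larger at any prime, and it is generic. Now use Lemma \ref{adj}(ii).

By Lemma \ref{adj}(i), $Z(\mathbf z)$ lies in the image of $\adj$. Setting $t=0$, we find that $Z(z(L,\psi))$ lies in $\adj(R\otimes{\det}^{-1}_\Lambda C(L,\psi))$. It is non-zero by Lemma \ref{complex}(iii). So the adjugate is non-zero and the ranks are one, and integrality at $\fP$ follows.
\end{proof}

\section{A Taylor-Wiles family}\label{sec TW}

It remains to treat $\fP=I$. We construct a deformation of $V$ in \S\ref{sec family}, compare four Heegner points in \S\ref{sec points}, and prove Theorems \ref{integral} and \ref{product} in \S\ref{sec end}.

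\subsection{Notation}
The element $\gamma$ and the group $G^0$ are now the same for the four pairs. Let $\vartheta^{\pm1}$ be the eigenvalues of $\gamma$ on $V$. Take $k:=\QQ_p(\vartheta)$, with ring of integers $\cO$. Choose blocks for all four pairs, with a common non-empty set of blocks of Taylor-Wiles type. Let $Q$ be the set of all their auxiliary primes, and $Q'\subset Q$ the subset coming from blocks of Taylor-Wiles type. The objects below depend on $m$, which we suppress, and assertions about them are meant for almost all $m$. ``Bounded'' means bounded independently of $m$.

Let $\mathbf q$ be the product of the primes $q\in Q'$. Let $\Delta_q$ be the quotient of $\FF_q^\times$ of order $p^m$, and set $\Delta:=\prod_q\Delta_q$. Let $X$ be the modular curve whose adelic level is the kernel of
$$U_0(N\mathbf q)\to\Delta;\quad\begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto(a_q/d_q)_q.$$
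This level contains $\widehat\ZZ^\times$, so all forms on $X$ have trivial central character. It has surjective determinant because $p$ is odd, so $X$ is geometrically connected. The covering $\varpi:X\to X_0(N\mathbf q)$ is Galois over $\QQ$ with group $\Delta$. It is unramified at the cusps, so its ramification indices divide $3$. Let $J$ be the Jacobian of $X$.

Let $\vartheta_q\in\cO$ be the root of $Y^2-a_qY+q$ which tends to $\vartheta$. Let $\pi_{q,1},\pi_{q,2}$ be the degeneracy maps, which satisfy $\pi_{q,1}U_q=T_q\pi_{q,1}-\pi_{q,2}$ and $\pi_{q,2}U_q=q\pi_{q,1}$. Set
$$\pr:=\phi_\ast\circ\prod_{q\in Q'}(\pi_{q,2}-\vartheta_q\pi_{q,1})\circ\varpi_\ast\in\Hom(J,E)\otimes\cO.$$
Consider the $\cO$-algebra of endomorphisms of $T_p(J)\otimes\cO$ generated by $\Delta$, the $U_q$ for $q\in Q'$, and the $T_v$ for $v\nmid N\mathbf q$. It is reduced (for the $U_q$, use \cite{CE}). It acts on $\pr$ through the character $\lambda$ with $\lambda(\Delta)=1$, $\lambda(U_q)=\vartheta_q$ and $\lambda(T_v)=a_v$. Let $\fh$ be its local factor through which $\lambda$ factors, and $H$ the corresponding summand of $T_p(J)\otimes\cO$. Set $\wp:=\ker\lambda\subset\fh$.

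We recall three standard facts, which follow from the Eichler-Shimura relation and local-global compatibility \cite{Ca}.
\begin{itemize}
\item There is a continuous pseudo-character $\mathsf t:G_\QQ\to\fh$ with $\mathsf t(\Fr_v)=T_v$ for $v\nmid Np\mathbf q$, and $g^2-\mathsf t(g)g+\cyc(g)=0$ on $H$.
\item The relation (\ref{ord}) holds on $H$. On $G_{\QQ_p}$ we have $\mathsf t=\mu_p+\cyc\mu_p^{-1}$, where the character $\mu_p$ is unramified and sends $\Fr_p$ to the unit root $\boldsymbol\alpha\in\fh$ of $Y^2-T_pY+p$.
\item On $G_{\QQ_q}$ we have $\mathsf t=\mu_q+\cyc\mu_q^{-1}$, where the character $\mu_q$ sends a suitable Frobenius element to $U_q$ and sends $\sigma_q$ to a generator $1+s_q$ of $\Delta_q$.
\end{itemize}
Write $s=(s_q)_{q\in Q'}$, so that $\cO[\Delta]$ is a quotient of $\cO[[s]]$. Let $\mathbf R$, $\mathbf h$ and $\mathbf H$ be the ultraproducts of $\cO[\Delta]$, $\fh$ and $H$. Taking limits gives a surjection $\mathbf R\to\cO[[s]]$.

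Suppose given an $\cO$-algebra homomorphism $\mathbf h\to k[\ve]$ which lifts the limit of $\lambda$, sends $s_q$ to $b_q\ve$, and sends $\mathsf t$ to the trace of the deformation with class $c\in H^1(\cG,\mathfrak{sl}(\overline V))$. Computing $\mathsf t(\sigma_q\Fr_q)-\mathsf t(\Fr_q)$ in two ways gives
\begin{equation}\label{mono}
\tr(c(\sigma_q)\gamma)=b_q(\vartheta-\vartheta^{-1}).
\end{equation}
This determines $c(\sigma_q)$, which commutes with $\gamma$ and is therefore a multiple of $\gamma-\gamma^{-1}$.

\subsection{Construction of the family}\label{sec family}
The number of generators of $H$ over $\cO[\Delta]$ need not be bounded. The next lemma replaces the usual multiplicity one theorems.

\begin{lemma}\label{different}
There are an integer $n_0$ independent of $m$ and an element $\mathsf d\in\fh\otimes_{\cO[\Delta]}\fh$ such that $(\lambda\otimes\lambda)(\mathsf d)=p^{n_0}$ and $(a\otimes1-1\otimes a)\mathsf d=0$ for all $a\in\fh$.
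\end{lemma}

\begin{proof}
Let $\mathfrak J$ be the kernel of the multiplication map $\fh\otimes_{\cO[\Delta]}\fh\to\fh$. Its Fitting ideal annihilates it, and is mapped by $\lambda\otimes\lambda$ onto the Fitting ideal of $\mathfrak J\otimes\cO=\wp/(\wp^2,s)$. So it suffices to bound the length of this $\cO$-module.

We first bound its number of generators. All residual constituents of $H$ come from $E[p]$, so $G_{\QQ(E[p])}$ acts on $H$ through a pro-$p$ group. This group is unramified outside a bounded number of primes, so by class field theory it has a bounded number of generators. The same then holds for the image of $G_\QQ$. By the trace identities for $2\times2$ matrices, the values of $\mathsf t$ on products of distinct generators generate an algebra containing all values of $\mathsf t$. So $\fh$ is generated over $\cO$ by the $s_q$, the $U_q$, $\boldsymbol\alpha$ and a bounded number of values of $\mathsf t$.

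Suppose that the exponent of $\wp/(\wp^2,s)$ is unbounded. Then there are surjections $\fh/(s)\to\cO\oplus(\cO/p^{j_m})\ve$ lifting $\lambda$, with $j_m\to\infty$. Their limit $\mathbf h\to\cO[\ve]$ sends one of the above generators outside $\cO$.

By \cite{Ro}, the image of $\mathsf t$ is the trace of a deformation of $\overline V$ to $k[\ve]$, with determinant $\cyc$. Its matrix entries are linear combinations of translates of the trace, so it is admissible. Since the trace form on matrices is non-degenerate, it is ordinary and is unramified at $Q\smallsetminus Q'$. It is unramified at $Q'$ by (\ref{mono}). So it is trivial by Lemma \ref{rigid}, and all values of $\mathsf t$ map into $\cO$. The images of $U_q$ and $\boldsymbol\alpha$ are then roots of $(Y-\vartheta)(Y-\vartheta^{-1})$ and $(Y-\alpha)(Y-\alpha^{-1})$ respectively. These polynomials are separable, so the images lie in $\cO$. This is a contradiction.
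\end{proof}

Fix a prime $r\notin S$ and set $\mathcal E:=T_r-r-1$. Note that $\lambda(\mathcal E)$ is non-zero and independent of $m$.

\begin{proposition}\label{family}
There are an ordinary deformation $\VV$ of $\overline V$ over $k[[s]]$, an $\mathbf R$-algebra homomorphism $\mathbf h\to k[[s]]$, and an $\mathbf h[\cG]$-linear map $\mathbf H\to\VV$, with the following properties.
\begin{itemize}
\item[(i)] Modulo $(s)$, the map $\mathbf H\to\VV$ is the limit of $\pr$.
\item[(ii)] The image of $\mathbf H$ in $\VV/(s)^n$ is a lattice, and the map to each quotient of it by a power of $p$ is the limit of Galois equivariant maps defined on $H$. In particular, $\VV/(s)^n$ is admissible.
\item[(iii)] There are two $\fh$-linear maps $H\to\fh$ whose ultraproducts induce a basis of the dual of $\VV$.
\item[(iv)] The class of each block of Taylor-Wiles type is the derivative of $\VV$ along a tangent vector of $k[[s]]$.
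\end{itemize}
\end{proposition}

\begin{proof}
Set $A_n:=k[[s]]/(s)^n$, $\mathbf h_n:=\mathbf h\otimes_{\mathbf R}A_n$ and $\mathbf H_n:=\mathbf H\otimes_{\mathbf R}A_n$. The element $\mathsf d_1:=(1\otimes\lambda)(\mathsf d)\in\fh/(s)$ kills $\wp$ and satisfies $\lambda(\mathsf d_1)=p^{n_0}$. So $e:=p^{-n_0}\mathsf d_1$ is an idempotent of $\mathbf h_1$ with $e\mathbf h_1=k$. It lifts uniquely to each $\mathbf h_n$, and $A_n\to e\mathbf h_n$ is surjective. Set
$$\VV_n:=e\mathbf H_n\quad\text{and}\quad\VV:=\varprojlim_n\VV_n.$$

We claim that $\pr:H/\wp H\to T\otimes\cO$ has kernel and cokernel of bounded exponent. Let $H_0$ be the $\fh$-part of $T_p(J_0(N\mathbf q))\otimes\cO$, and consider $\varpi_\ast:H/(s)\to H_0$. By the five-term homology sequence for the covering of the orbifold $X/\Delta$ by $X$, its cokernel is a quotient of $\Delta\otimes\cO$, and three times its kernel lies in the image of $H_2(\Delta,\cO)$. Galois acts trivially on these groups. So $3\mathcal E$ kills the kernel and cokernel, by the Eichler-Shimura relation. Next, $H_0/\wp H_0$ has rank two by the theory of newforms. Its torsion is killed by $p^{n_0}$, since $\mathsf d_1$ maps $H_0/\wp H_0$ to the torsion-free module $H_0$. Finally, $(\pi_{q,2}-\vartheta_q\pi_{q,1})\pi_{q,1}^\ast$ induces on $T\otimes\cO$ multiplication by $a_q-\vartheta_q(q+1)$, which tends to $\vartheta^{-1}-\vartheta\ne0$. The claim follows, and so $\pr$ induces $\VV_1\simeq\overline V$.

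For $h'\in T_p(J)\otimes\cO$, the intersection pairing gives an $\cO[\Delta]$-linear map
$$H\to\cO[\Delta];\quad h\mapsto\sum_{\delta\in\Delta}(\delta^{-1}h,h')\delta.$$
Modulo $(s)$ it is $h\mapsto(\varpi_\ast h,\varpi_\ast h')$. The intersection pairing on $X_0(N\mathbf q)$ is perfect, and $\mathcal E$ kills the cokernel of $\varpi_\ast$. So we obtain $\cO[\Delta]$-linear maps $\varphi_1,\varphi_2:H\to\cO[\Delta]$ which lift the two coordinates of $\lambda(\mathcal E)\pr$. They induce a map $\VV_n\subset\mathbf H_n\to A_n^2$ which is bijective modulo $(s)$. As $\VV_n$ is generated by two elements, this map is an isomorphism. Hence $\VV$ is free of rank two, and $e\mathbf h_n=A_n$. This gives the two maps in the statement, and (i).

Write $e=p^{-j}\widetilde e$ in $\mathbf h_n$, with $\widetilde e\in\mathbf h$. Then $\mathbf H\to\VV_n\simeq A_n^2$ is $p^{-j}$ times the limit of the maps $(\varphi_1,\varphi_2)\circ\widetilde e$. This gives (ii).

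The relation $g^2-\mathsf t(g)g+\cyc(g)=0$ holds on $\VV$. It gives $\det g=\cyc(g)$ whenever $g$ is not scalar on $\overline V$, and such elements generate $\cG$. So $\VV$ has determinant $\cyc$ and trace $\mathsf t$. It is ordinary since (\ref{ord}) holds on $H$.

Write $\mathsf d=\sum_ja_j\otimes a'_j$. The maps $h\mapsto\sum_j\varphi_i(a_jh)a'_j$ are $\fh$-linear by Lemma \ref{different}. Their composites with $\lambda$ are the coordinates of $p^{n_0}\lambda(\mathcal E)\pr$. This proves (iii).

Let $c$ be the class of a block of Taylor-Wiles type. By (\ref{mono}), some tangent vector gives a class $c'$ with $c'(\sigma_q)=c(\sigma_q)$ for all $q\in Q'$. Both classes are ordinary, which is a linear condition, and $c-c'$ is unramified at $Q$. So $c=c'$ by Lemma \ref{rigid}.
\end{proof}

\subsection{Four Heegner points}\label{sec points}
Let $L$ be $K$ or $K'$, embedded in $M_2(\QQ)$ with fixed point $h_L$. For $n$ prime to $N\mathbf q$, write $P_n=[h_L,g_n]$ adelically. Every prime $v\mid N\mathbf q$ splits in $M$. So we may assume that for these $v$ the component $g_{n,v}$ is independent of $n$ and conjugates $L_v$ to the diagonal matrices. Let $w$ have component $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ at each $q\in Q'$ and component $1$ elsewhere, and set
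$$\widetilde P_n:=[h_L,g_nw]\in X.$$
A diagonal matrix lies in $wU_0(q)w^{-1}$ exactly when its entries are units congruent modulo $q$. It is then scalar modulo $q$, so $\widetilde P_n$ is defined over $L[n\mathbf q]$. On the image of this point in $X_0(N\mathbf q)$, the map $\pi_{q,1}$ removes $q$ from the conductor and $\pi_{q,2}$ retains it. For each pair, set
$$y(L,\psi):=\sum_{\sigma\in\Gal(L[f\mathbf q]/L)}\psi(\sigma)\sigma(\mathcal E\widetilde P_f)\in J(M).$$
We write $y_1,\ldots,y_4$ for these points.

\begin{proposition}\label{four}
For every Hecke-linear map $\Theta:J(M)\otimes\cO\to\fh$, we have
$$\Theta(y_1)^2\Theta(y_2)^2=\Theta(y_3)^2\Theta(y_4)^2.$$
\end{proposition}

\begin{proof}
As $\fh$ is reduced and flat over $\cO$, we may compose $\Theta$ with a character $\fh\to\overline\QQ_p\simeq\CC$. Let $g$ be the corresponding newform. Its level $N_g$ divides $N\mathbf q^2$. Let $\Pi$ be the $g$-component of $\varinjlim\Hom(J',A_g)\otimes\CC$, where $J'$ runs over the Jacobians of all modular curves. This is the finite part of the automorphic representation of $g$ (see \cite[\S3.2]{YZZ}). Let $\mathcal A$ be the $g$-component of $A_g(M)\otimes\CC$. Then $\Theta$ is a sum of composites of elements of $\Pi$ of the level of $X$ with linear forms on $\mathcal A$.

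We map each modular curve to its Jacobian by means of cusps. For $\varphi\in\Pi$ spherical outside $N\mathbf q$, let $\mathcal P(\varphi)\in\mathcal A$ be the average of $\psi(\sigma)\varphi(\sigma[h_L,g_f])$ over $\sigma\in\Gal(L^{\rm ab}/L)$. The character $\psi$ is locally trivial at each $v\mid N\mathbf q$. So, by the reciprocity law for CM points, $\mathcal P$ is invariant under the diagonal torus of ${\rm GL}_2(\QQ_v)$. The space of invariant linear forms on $\Pi_v$ is one dimensional (see \cite[Theorem 1.3]{YZZ}). It is spanned by the normalized Hecke integral, which does not vanish on the new vector. Hence
$$\mathcal P(\varphi)=l(\varphi)\mathcal P(\varphi_{\rm new}),$$
where the linear form $l$ does not depend on the pair.

Let $R(L,\psi)\in\mathcal A$ be the point in (\ref{GZ}) for $\varphi_{\rm new}$ and $\rho=\psi$. We have $[L[f\mathbf q]:L[f]]=u_f^{-1}\prod_q(q-1)$. So for $\varphi$ of the level of $X$, $\varphi(y(L,\psi))$ is a multiple of $R(L,\psi)$ by a scalar which does not depend on the pair. It is therefore enough to prove
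\begin{equation}\label{sym}
R_1^2R_2^2=R_3^2R_4^2\quad\text{in }\Sym^4\mathcal A.
\end{equation}

Let $\eta$ be a character of $\Gal(M/\QQ)$. The root number of $g\otimes\eta$ is $\eta(-1)$ times that of $g$. Let $\mathscr L_\eta$ be $L(g\otimes\eta,1)$ if it is $1$, and $L'(g\otimes\eta,1)$ if it is $-1$. Then (\ref{GZ}) reads
$$\widehat h_g(R(L,\psi))=C_{\varphi_{\rm new}}\,f\sqrt{|D_L|}\,\mathscr L_\psi\mathscr L_{\psi\epsilon_L}.$$
If some $\mathscr L_\eta$ vanishes, then both sides of (\ref{sym}) are zero. Otherwise, by the theorem of Gross-Zagier and Kolyvagin-Logachev (see \cite[Theorem A]{Zh}), the $\eta$-eigenspace of $\mathcal A$ has dimension zero or one according as the root number is $1$ or $-1$. Set $v_\eta:=1$ in the first case, and let $v_\eta$ be a real eigenvector of height one in the second. Then $R(L,\psi)^2=\widehat h_g(R(L,\psi))\,v_\psi^2v_{\psi\epsilon_L}^2$. So both sides of (\ref{sym}) are equal to
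$$C_{\varphi_{\rm new}}^2\,|D_KD_{K'}|\prod_\eta\mathscr L_\eta v_\eta^2.\qedhere$$
\end{proof}

\subsection{Proof of the product formula}\label{sec end}

\begin{proof}[Proof of Theorem \ref{integral}]
Fix a pair, and let $\Psi$ be as in (\ref{Psi}). Set
$$A:=k[[t_0,t,s]]\quad\text{and}\quad\cW:=\VV\otimes\cN(\Psi).$$
This family realizes $\Xi$, by Proposition \ref{family}(iv).

Let $n$ be the product of $f$ and the primes in $Q\smallsetminus Q'$. The $\fh$-components of the points
$$\boldsymbol\alpha^{-i}\mathcal E\widetilde P_{np^i}-\boldsymbol\alpha^{-i-1}\mathcal E\widetilde P_{np^{i-1}}\in J(L[n\mathbf qp^i])\otimes\cO$$
are norm compatible. By Proposition \ref{family}(ii), their Kummer classes give a class $\mathbf z\in H^1(\cG,\cW)$, as in the proof of Proposition \ref{away}. The points reduce to zero above $p$, by norm compatibility. Since $T_p$ is a unit in $\fh$, the kernel of reduction on $H$ is the part on which $I_p$ acts by $\cyc$, and it maps into $\VV^+$. At all other places the local cohomology vanishes. Hence $\mathbf z\in\Sel(\cW)$.

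We use (\ref{norm}) and Proposition \ref{family}(i) to specialize at $s=t=0$. A prime $\ell\in Q\smallsetminus Q'$ contributes the factor $a_\ell-\Fr_{\mathfrak l}-\Fr_{\mathfrak l}^{-1}$. A prime $q\in Q'$ contributes $a_q-\Fr_{\mathfrak q}-\Fr_{\mathfrak q}^{-1}-\vartheta_q(q-1)$. Both tend to $\vartheta+\vartheta^{-1}-2$. So
\begin{equation}\label{spec1}
\mathbf z|_{s=t=0}=C_0\cdot z(L,\psi),\qquad C_0:=\lambda(\mathcal E)(\vartheta+\vartheta^{-1}-2)^{\#Q}\in k^\times.
\end{equation}
In particular $\mathbf z\ne0$. By Corollary \ref{generic} and Lemma \ref{adj}(i), there is an element
$$\widetilde\fz(L,\psi)\in{\det}_A^{-1}C(\cW)\quad\text{with}\quad\adj(\widetilde\fz(L,\psi))=Z(\mathbf z).$$
By (\ref{spec1}), its specialization at $s=t=0$ is $\pm C_0^2\fz(L,\psi)$. Thus $\fz(L,\psi)$ is integral at $I$. It is integral at the other primes of height one by Proposition \ref{away}, and $\Lambda$ is normal.
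\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
We keep the notation of the last proof. At the closed point, $\widetilde\fz(L,\psi)$ specializes to $\pm C_0^2\fz_0(L,\psi)$, and $C_0$ does not depend on the pair. We now approach this point from another direction.

Set $d_\eta:=\dim\Sel(\overline V\otimes\eta)$. By Corollary \ref{generic}, exactly one of $d_\psi$ and $d_{\psi\epsilon_L}$ is odd for each pair. Choose a combination $c$ of blocks of Taylor-Wiles type such that, for all four $\eta$, the radical of $B_c$ on $\Sel(\overline V\otimes\eta)$ has dimension at most one. This is possible, since by Lemma \ref{span} these are four non-empty Zariski open conditions. Let $(b_q)_q$ be the corresponding tangent vector. We specialize along
$$A\to k[[x]];\qquad t_0,t\mapsto0,\quad s_q\mapsto b_qx,$$
and set $F:=k((x))$. Let $\widetilde\fz_1,\ldots,\widetilde\fz_4$ be the images of the elements $\widetilde\fz(L,\psi)$.

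The complex $C(\cW)$ becomes $C_\psi\oplus C_{\psi\epsilon_L}$. Here $C_\eta$ is the Selmer complex of $\VV\otimes\eta$ over $k[[x]]$. It is square and does not depend on the pair. Let $\Phi_\eta$ be its matrix. By Proposition \ref{bock}, $\Phi_\eta$ is invertible over $F$ if $d_\eta$ is even, and has corank at most one if $d_\eta$ is odd. In the second case the corank is exactly one, because $\det\Phi=0$ over $A$.

Let $\cG_M\subset\cG$ be the subgroup fixing $M$, and set $\cH:=F\otimes H^1(\cG_M,\VV\otimes k[[x]])$. Restriction embeds $H^1(C_\eta)$ in the $\eta$-eigenspace of $\cH$. We define injective linear maps
$$j_\eta:{\det}^{-1}C_\eta\to\Sym_F\cH.$$
If $d_\eta$ is even, $j_\eta$ sends the standard basis to $\det\Phi_\eta$. If $d_\eta$ is odd, choose a basis $v$ of $H^1(C_\eta)$. Then $Z(v)\ne0$ by Lemma \ref{complex}(iii), and we set $j_\eta(\mathfrak b):=av^2$ when $\adj(\mathfrak b)=aZ(v)$. Since $\Sym_F\cH$ is a domain, the product of the four maps $j_\eta$ is injective on $\bigotimes_\eta{\det}^{-1}C_\eta$.

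Let $\mathbf y_i\in\cH$ be the limit of the Kummer classes of $y_i$. For the $i$-th pair $(L,\psi)$, set
$$\mathsf e_i:=(1-\psi(p)\boldsymbol\alpha^{-1})(1-\psi\epsilon_L(p)\boldsymbol\alpha^{-1})\prod_{\ell\in Q\smallsetminus Q'}(T_\ell-2)\in k[[x]].$$
Note that $\mathsf e_1\mathsf e_2=\mathsf e_3\mathsf e_4$. By (\ref{norm}), the specialization of $\mathbf z$ restricts on $\cG_M$ to
$$\mathsf e_i\bigl(\mathbf y_i\otimes e_1+\psi(\tau)\tau\mathbf y_i\otimes e_2\bigr).$$
Its two coordinates in the basis $(e_1\pm e_2)/2$ have sum $2\mathsf e_i\mathbf y_i$, and the coordinate with $d_\eta$ even is zero. These basis vectors are orthogonal and have self-pairing $\pm1/2$. Also, the adjugate of $\Phi_\psi\oplus\Phi_{\psi\epsilon_L}$ is the adjugate of the singular summand times the determinant of the other. So the defining equation of $\widetilde\fz(L,\psi)$ gives
$$(j_\psi\cdot j_{\psi\epsilon_L})(\widetilde\fz_i)=\pm2\,\mathsf e_i^2\,\mathbf y_i^2.$$
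We shall prove that
\begin{equation}\label{limit}
\mathbf y_1^2\mathbf y_2^2=\mathbf y_3^2\mathbf y_4^2\quad\text{in }\Sym^4_F\cH.
\end{equation}
This implies $\widetilde\fz_1\otimes\widetilde\fz_2=\pm\widetilde\fz_3\otimes\widetilde\fz_4$, and the theorem follows on setting $x=0$.

Lift $\gamma$ to $G_M$. For a cocycle $\kappa$ with values in $H$ or in $\VV\otimes k[[x]]$, set
$$\kappa^\circ(g):=(2-\mathsf t(\gamma))\kappa(g)-(g-1)(\gamma^{-1}-1)\kappa(\gamma).$$
Since $(\gamma^{-1}-1)(\gamma-1)=2-\mathsf t(\gamma)$, this depends only on the class of $\kappa$. Evaluate $\kappa^\circ$ at an element $g\in\cG_M$ and apply one of the maps of Proposition \ref{family}(iii). This gives a linear form on $\cH$. These forms separate the points of $\cH$, because $2-\mathsf t(\gamma)$ is a unit in $k[[x]]$.

On limits of Kummer classes, any $\ZZ$-linear combination of these forms is induced by a sequence of Hecke-linear maps $J(M)\otimes\cO\to\fh$. By Proposition \ref{four}, the two sides of (\ref{limit}) take the same value on each such combination. The forms span the dual of $\sum_iF\mathbf y_i$, and $F$ has characteristic zero. So their $\ZZ$-linear combinations are Zariski dense in this dual, and (\ref{limit}) follows.
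\end{proof}

\end{document}
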